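\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ddc}{dd^c}
\newcommand{\dc}{d^c}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Bif}{\operatorname{Bif}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Tb}{T_{\rm bif}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}

\title[Connectedness of Julia sets]{Connectedness of Julia sets and a Bertini theorem for closed positive currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

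\begin{abstract}
We prove that the Julia set of order $p$ of a holomorphic endomorphism of $\PP^k$ is connected for every $p<k$. This range is optimal, and the result was known for $p\le k/2$. It is a special case of a Bertini theorem for products of closed positive $(1,1)$-currents on quasi-projective manifolds, which also applies to higher bifurcation loci. The main tool is a Poincar\'e inequality for products of K\"ahler forms in which no derivative of the potentials needs to be controlled.
\end{abstract}

\maketitle

\noindent {\bf Classification AMS 2020}: 32U40, 37F80, 37F46, 32W20.

\smallskip
\noindent {\bf Keywords:} Julia set, Green current, bifurcation current, Bertini theorem, Poincar\'e inequality, complex Hessian equation.

\section{Introduction}

We study the topology of the support of a product of closed positive $(1,1)$-currents. Several of the basic sets of complex dynamics, in the dynamical space as well as in the parameter space, are defined as such supports (see, e.g., \cite{Sibony,DS,BB,Dujardin-survey}).

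Let $f$ be a holomorphic endomorphism of $\PP^k$ of degree $d\ge2$, and let $\omega_{\rm FS}$ be the Fubini--Study form. The Green current $T:=\lim_{m\to\infty} d^{-m}(f^m)^*\omega_{\rm FS}$ has continuous potentials, so its powers are well defined. The \emph{Julia set of order $p$} is
$$J_p:=\supp T^p,\qquad 1\le p\le k.$$
These sets form a decreasing sequence of totally invariant compact sets. The first one is the complement of the Fatou set, and the last one is the support of the measure of maximal entropy.

Forn\ae ss and Sibony \cite{FS} proved that $J_p$ is connected if $p\le k/2$; see also \cite{Sibony,DS}. In that range any two non-zero closed positive $(p,p)$-currents on $\PP^k$ have intersecting supports, so every such current has connected support. This argument stops at $p=k/2$, as two disjoint lines in $\PP^3$ show. At the other end, $J_k$ can be a Cantor set. This happens for the extension to $\PP^k$ of the map $(z_1^2+c,\ldots,z_k^2+c)$ with $|c|>2$. As far as we know, the range $k/2<p<k$ has remained open, starting with $J_2\subset \PP^3$. One difficulty is that Green currents need not be laminar, even outside $J_k$ \cite{Dujardin-nonlaminar}. For connectedness properties of attractors, we refer to \cite{Taflin}. Our first theorem settles all the remaining cases.

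\begin{theorem}\label{th-julia}
Let $f$ be a holomorphic endomorphism of $\PP^k$ of degree at least $2$ and let $1\le p\le k-1$. Then $J_p$ is connected. More generally, $J_p\setminus Z$ is connected for every proper algebraic subset $Z$ of $\PP^k$.
\end{theorem}

The proof uses only the fact that $T^p$ is a product of $(1,1)$-currents. Let $U$ be a connected quasi-projective manifold of dimension $n$. We say that a closed positive $(1,1)$-current on $U$ is \emph{admissible} if the following conditions hold:
\begin{itemize}
\item[(i)] its local potentials are locally bounded on $U$;
\item[(ii)] it extends to a closed positive current on a smooth projective compactification of $U$.
\end{itemize}
No condition is imposed on the singularities or on the cohomology class of the extension. Products of admissible currents are taken on $U$ in the sense of Bedford and Taylor \cite{BT}, and their supports are closed subsets of $U$.

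\begin{theorem}\label{th-bertini}
Let $1\le p\le n-1$ and let $T_1,\ldots,T_p$ be admissible currents on $U$ such that
\begin{equation}\label{eq-hyp}
T_j^{\,j+1}\not=0\qquad\text{for } 1\le j\le p.
\end{equation}
Put $K:=\supp (T_1\wedge\cdots\wedge T_p)$. Then
\begin{itemize}
\item[(i)] $K$ is non-empty and connected;
\item[(ii)] for every connected open neighborhood $N$ of $K$ in $U$, the homomorphism $\pi_1(N)\to\pi_1(U)$ is surjective.
\end{itemize}
In particular, if $T$ is admissible and $T^{p+1}\ne0$, then $\supp T^p$ is connected.
\end{theorem}

The model for this statement is Bertini's theorem in the form given in \cite{FL}. If the image of a morphism from $U$ to a projective space has dimension at least $p+1$, then the preimage of a general linear subspace of codimension $p$ is connected, and its fundamental group surjects onto $\pi_1(U)$. Condition \eqref{eq-hyp} plays the role of the assumption on the dimension. The example of $J_k$ shows that in the last assertion it is not enough to assume $T^p\ne 0$. We note the following special case.

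\begin{corollary}
Let $G$ be a locally bounded plurisubharmonic (psh for short) function on $\C^n$ with $G(z)\le \log(1+\|z\|)+O(1)$. If $p\ge1$ and $(\ddc G)^{p+1}\neq0$, then the support of $(\ddc G)^p$ is a connected subset of $\C^n$.
\end{corollary}

We turn to parameter spaces. Let $\End_d^k$ be the space of endomorphisms of $\PP^k$ of degree $d\ge 2$. An \emph{algebraic family} is a morphism $\lambda\mapsto f_\lambda$ from a connected quasi-projective manifold $\Lambda$ to $\End_d^k$. The sum $L(f_\lambda)$ of the Lyapunov exponents of the measure of maximal entropy is a continuous psh function of $\lambda$, and $\Tb:=\ddc L$ is the bifurcation current \cite{DeMarco,BB}. Put
$$\Bif_p:=\supp \Tb^p\subset\Lambda.$$
When $k=1$, the set $\Bif_1$ is the usual bifurcation locus, and $\Bif_p$ is the locus where $p$ critical points bifurcate independently, in the sense made precise in \cite{Dujardin-supports}.

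\begin{theorem}\label{th-bif}
In every algebraic family of endomorphisms of $\PP^k$, the set $\Bif_p$ is connected whenever $\Bif_{p+1}$ is non-empty. In particular,
\begin{itemize}
\item[(i)] in the space of rational maps of degree $d$, the set $\Bif_p$ is connected for $1\le p\le 2d-3$, and so is its image in the moduli space;
\item[(ii)] in the space of monic centered polynomials of degree $d$, the set $\Bif_p$ is connected for $1\le p\le d-2$.
\end{itemize}
\end{theorem}

The last non-empty bifurcation locus of a family can be disconnected. For instance, in the family $z^2+\lambda^2+10$ it consists of two copies of the boundary of the Mandelbrot set.

On a compact manifold, and for bounded potentials in K\"ahler classes, we have a quantitative statement which does not require projectivity. It already implies the first assertion of Theorem \ref{th-julia}.

\begin{theorem}\label{th-poincare}
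Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $n$. Let $1\le p\le n-1$ and $A\ge1$. For $1\le j\le p$, let $T_j=\theta_j+\ddc u_j$ be a closed positive current, where $\theta_j$ is a K\"ahler form and
$$A^{-1}\omega\le\theta_j\le A\omega,\qquad \|u_j\|_{L^\infty}\le A.$$
Put $R:=T_1\wedge\cdots\wedge T_p\wedge\omega^{n-p-1}$. Then
\begin{equation}\label{eq-poincare}
\inf_{c\in\R}\int_X(\phi-c)^2\,R\wedge\omega\le C\int_X d\phi\wedge\dc\phi\wedge R
\end{equation}
for every smooth real function $\phi$, where $C$ depends only on $n$, $A$ and the first positive eigenvalue of the Laplacian of $\omega$. In particular, $\supp(T_1\wedge\cdots\wedge T_p)$ is connected.
\end{theorem}

Uniform Sobolev and Poincar\'e inequalities without curvature assumptions were proved in \cite{GPSS,GT} and, for big classes, in \cite{NV}. They concern the pair $(T^{n-1},T^n)$, where $T$ is a K\"ahler metric on a Zariski open set and $T^n$ satisfies an integrability condition. Inequality \eqref{eq-poincare} gives no gain of integrability. On the other hand, it allows the currents to be distinct and their product to be carried by a set of Lebesgue measure zero.

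Let us describe the method. One could try to approximate the product by complete intersections and to use the classical Bertini theorem. This is not enough, because the parts of the complete intersections which join two pieces of the support may lose all their mass in the limit. A Poincar\'e inequality with a uniform constant rules this out. As in \cite{GPSS,NV}, we prove the inequality for smooth approximations and then pass to the limit.

The main step is Proposition \ref{prop-exchange}. It replaces one factor $T_j$ by $\omega$, at the price of modifying the test function, so that after $p$ steps we arrive at the usual Poincar\'e inequality. The modified function solves a linear elliptic equation, and its energy is estimated by integrating the pointwise Hodge index inequality against a weight. The use of the Hodge index theorem to prove connectedness is classical on surfaces \cite{Ramanujam}. Integrating the pointwise inequality is the Bochner method of Shenfeld and van Handel \cite{SvH}. The weights play the same role as in the twisted $L^2$ estimates of \cite{DF83,OT}.

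For Theorem \ref{th-poincare} the weight is the potential itself. For Theorem \ref{th-bertini} the potentials are unbounded at infinity, and we construct the weights by solving auxiliary complex Hessian equations. This is the only place where \eqref{eq-hyp} is used.

\section{Uniform estimates for smooth forms}\label{sec-smooth}

We use the normalization $\dc=\frac{i}{2\pi}(\bar\partial-\partial)$. All functions are real-valued. Let $Y$ be a connected complex manifold of dimension $n\ge2$. If $\Theta$ is a form of bidegree $(n-1,n-1)$, then
\begin{equation}\label{eq-sym}
dg\wedge\dc h\wedge\Theta=dh\wedge\dc g\wedge\Theta
\end{equation}
for locally Lipschitz functions $g,h$. When $\Theta$ is positive, we put
$$\E_\Theta(g,h):=\int_Y dg\wedge\dc h\wedge\Theta,\qquad \E_\Theta(g):=\E_\Theta(g,g)\ge0.$$
We start with a standard inequality of Hardy type.

\begin{lemma}\label{le-hardy}
Let $\Theta$ be a smooth closed positive $(n-1,n-1)$-form and $v$ a smooth function on $Y$. For every Lipschitz function $h$ with compact support, we have
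$$\int_Y h^2e^v\,\ddc v\wedge\Theta\le\int_Y e^v\,dh\wedge\dc h\wedge\Theta.$$
\end{lemma}

\begin{proof}
Apply Stokes' formula to $h^2e^v\dc v\wedge\Theta$ and use \eqref{eq-sym}. We find that the right-hand side minus the left-hand side is equal to
$$\int_Y e^v(dh+h\,dv)\wedge(\dc h+h\,\dc v)\wedge\Theta,$$
which is non-negative.
\end{proof}

In the rest of this section, $T$ is a K\"ahler form on $Y$, $S$ is a product of $n-2$ K\"ahler forms ($S=1$ if $n=2$), and $w\ge0$ is a smooth function. Alexandrov's inequality for mixed discriminants (see, e.g., \cite{Gromov}) says that, at each point and for every real $(1,1)$-form $\gamma$,
\begin{equation}\label{eq-alex}
\gamma\wedge T\wedge S=a\,T^2\wedge S\quad\Longrightarrow\quad\gamma^2\wedge S\le a^2\,T^2\wedge S.
\end{equation}

\begin{lemma}\label{le-bochner}
Assume either that $D=Y$ is compact, or that $D=\{\tau<0\}\Subset Y$, where $\tau$ is a smooth psh function having $0$ as a regular value. Let $\psi\in\mathscr C^\infty(\overline D)$ vanish on $\partial D$, and write $\ddc\psi\wedge T\wedge S=a\,T^2\wedge S$. Then
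$$-\int_D\ddc w\wedge d\psi\wedge\dc\psi\wedge S\le\int_D w\,a^2\,T^2\wedge S.$$
\end{lemma}

\begin{proof}
Consider the form
$$\Xi:=\big(w\,\dc\psi\wedge\ddc\psi-d\psi\wedge\dc w\wedge\dc\psi\big)\wedge S.$$
By \eqref{eq-sym} with $\Theta=\ddc\psi\wedge S$, we have
$$d\Xi=w\,(\ddc\psi)^2\wedge S+\ddc w\wedge d\psi\wedge\dc\psi\wedge S.$$
If $\partial D\ne\emptyset$, write $\psi=h\tau$ near $\partial D$ with $h$ smooth. The restrictions of $d\psi$ and $d\tau$ to $\partial D$ vanish. Hence
$$\Xi|_{\partial D}=w\,h^2\,\dc\tau\wedge\ddc\tau\wedge S|_{\partial D}.$$
This form is non-negative for the boundary orientation, because $d\tau\wedge\dc\tau\wedge\ddc\tau\wedge S\ge0$. Thus $\int_D d\Xi\ge0$ in both cases. Since $w\ge0$, we conclude by applying \eqref{eq-alex} to $\gamma=\ddc\psi$.
\end{proof}

The following estimate is the basis of everything that follows. Its constant does not depend on $Y$, $T$ or $S$.

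\begin{proposition}\label{prop-exchange}
Assume that $Y$ is compact or Stein. Let $\omega$ be a K\"ahler form on $Y$ and $\delta>0$ a constant such that
\begin{equation}\label{eq-weight}
(T-\ddc w)\wedge S\ge\delta\,\omega\wedge S.
\end{equation}
Then for every $\phi\in\mathscr C^\infty_c(Y)$ there is a Lipschitz function $\psi$ with compact support such that $\sup|\psi|\le\sup|\phi|$ and
\begin{equation}\label{eq-exchange}
\E_{\omega\wedge S}(\psi)+\int_Y e^{-w}(\phi-\psi)^2\,\omega\wedge T\wedge S\le\delta^{-1}\,\E_{T\wedge S}(\phi).
\end{equation}
\end{proposition}

\begin{proof}
If $Y$ is compact, put $D:=Y$. If $Y$ is Stein, let $D$ be a regular sublevel set of a smooth psh exhaustion function, large enough to contain $\supp\phi$. Consider the problem
\begin{equation}\label{eq-linear}
\ddc\psi\wedge T\wedge S=e^{-w}(\psi-\phi)\,T^2\wedge S\ \text{ on }D,\qquad\psi=0\ \text{ on }\partial D.
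\end{equation}
The equation is linear and elliptic, since $T\wedge S$ is strictly positive. As $e^{-w}>0$, it has a unique solution $\psi\in\mathscr C^\infty(\overline D)$, and the maximum principle gives $\sup|\psi|\le\sup|\phi|$. We extend $\psi$ by zero outside $D$ and put
$$g:=\phi-\psi,\qquad I:=\int_Y e^{-w}g^2\,T^2\wedge S.$$
Multiplying \eqref{eq-linear} by $g$ and integrating by parts, we get $\E_{T\wedge S}(g,\psi)=I$. Therefore
\begin{equation}\label{eq-pyth}
\E_{T\wedge S}(\phi)=\E_{T\wedge S}(\psi)+\E_{T\wedge S}(g)+2I.
\end{equation}

We apply Lemma \ref{le-bochner}, in which $a=-e^{-w}g$. Using \eqref{eq-weight} and the inequality $we^{-w}\le1$, we obtain
\begin{equation}\label{eq-first}
\delta\,\E_{\omega\wedge S}(\psi)\le\E_{T\wedge S}(\psi)+\int_D we^{-2w}g^2\,T^2\wedge S\le\E_{T\wedge S}(\psi)+I.
\end{equation}
Next, by \eqref{eq-weight} and Lemma \ref{le-hardy} with $v=-w$, $h=g$ and $\Theta=T\wedge S$, we have
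\begin{equation}\label{eq-second}
\delta\int_Y e^{-w}g^2\,\omega\wedge T\wedge S\le I-\int_Y e^{-w}g^2\,\ddc w\wedge T\wedge S\le I+\E_{T\wedge S}(g).
\end{equation}
In view of \eqref{eq-pyth}, the sum of \eqref{eq-first} and \eqref{eq-second} gives \eqref{eq-exchange}.
\end{proof}

\section{Poincar\'e inequalities for bounded potentials}\label{sec-bounded}

We will use the following regularization theorem.

\begin{theorem}[\cite{Demailly,BK}]\label{th-reg}
Let $\theta$ be a K\"ahler form on a compact complex manifold and let $u$ be a $\theta$-psh function. Then there are smooth functions $u_\ell$ decreasing to $u$ such that $\theta+\ddc u_\ell>0$.
\end{theorem}

We also recall from \cite{BT} that products of closed positive $(1,1)$-currents with locally bounded potentials are continuous along decreasing sequences of potentials, and that they have no mass on proper analytic subsets.

\begin{proof}[Proof of Theorem \ref{th-poincare}]
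For a fixed $\phi$, both sides of \eqref{eq-poincare} are continuous under weak convergence of $R$. By Theorem \ref{th-reg}, we can therefore assume that the $T_j$ are smooth K\"ahler forms and that $-A\le u_j\le A+1$. For $0\le j\le p$, put
$$R_j:=T_1\wedge\cdots\wedge T_j\wedge\omega^{n-1-j},\qquad\mu_j:=R_j\wedge\omega.$$
Let $P_j$ be the best constant in the inequality
$$\inf_{c\in\R}\int_X(\phi-c)^2\mu_j\le P_j\,\E_{R_j}(\phi).$$
It is the same for smooth and for Lipschitz functions. The constant $P_0$ depends only on $n$ and on the first positive eigenvalue of the Laplacian of $\omega$.

Let $j\ge1$ and $S:=T_1\wedge\cdots\wedge T_{j-1}\wedge\omega^{n-1-j}$. Then
$$R_j=T_j\wedge S,\qquad R_{j-1}=\omega\wedge S,\qquad\mu_j=T_j\wedge R_{j-1}.$$
The function $w:=u_j+A$ takes values in $[0,2A+1]$, and $T_j-\ddc w=\theta_j\ge A^{-1}\omega$. Given a smooth function $\phi$, Proposition \ref{prop-exchange} provides $\psi$ such that
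$$\E_{R_{j-1}}(\psi)\le A\,\E_{R_j}(\phi),\qquad\int_X(\phi-\psi)^2\mu_j\le Ae^{2A+1}\,\E_{R_j}(\phi).$$
For every constant $c$, Lemma \ref{le-hardy} with $v=u_j$, $h=\psi-c$ and $\Theta=R_{j-1}$ gives
$$\int_X(\psi-c)^2\mu_j\le e^{2A+1}\Big(\E_{R_{j-1}}(\psi)+A\int_X(\psi-c)^2\mu_{j-1}\Big).$$
Choosing $c$ to minimize the last integral, we deduce that
$$P_j\le2Ae^{2A+1}(2+AP_{j-1}).$$
This proves \eqref{eq-poincare} by induction on $j$.

Finally, we return to the original currents. Suppose that the support of $T_1\wedge\cdots\wedge T_p$ is the union of two disjoint non-empty compact sets. Both have positive mass for the trace measure $R\wedge\omega$. A smooth function equal to $1$ near the first set and to $0$ near the second one then contradicts \eqref{eq-poincare}.
\end{proof}

\section{Auxiliary Hessian equations}\label{sec-hessian}

In this section and the next one, we keep the assumptions of Theorem \ref{th-bertini}. Let $X$ be a smooth projective compactification of $U$ to which all the $T_j$ extend. It exists because finitely many compactifications are dominated by a common one, and closed positive $(1,1)$-currents can be pulled back to it. For a suitable projective embedding, there is a hyperplane section $H$ of $X$ containing $X\setminus U$.

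It is enough to prove the theorem on $X\setminus H$. Indeed, the products in question have no mass on $H\cap U$. Hence \eqref{eq-hyp} holds on $X\setminus H$, and $K\setminus H$ is dense in $K$. Moreover, $N\setminus H$ is connected and $\pi_1(X\setminus H)\to\pi_1(U)$ is surjective. So from now on we assume that
$$U=X\setminus H.$$
In particular, $U$ is affine. Let $\omega$ be the restriction to $X$ of the Fubini--Study form. We have $[H]=\omega+\ddc\rho$, where $\rho$ is smooth on $U$ and tends to $-\infty$ along $H$.

Adding a large multiple of $[H]$ to the extension of $T_j$ does not change $T_j$ on $U$. We can thus write $T_j=\theta_j+\ddc u_j$ on $U$, where $\theta_j\ge\omega$ is a K\"ahler form on $X$, and $u_j$ is a $\theta_j$-psh function on $X$ which is locally bounded on $U$. Let $(u_{j,\ell})_{\ell\ge1}$ be a sequence decreasing to $u_j$ as in Theorem \ref{th-reg}. It is uniformly bounded on each compact subset of $U$. We define smooth forms on $X$ by
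\begin{gather*}
T_{j,\ell}:=\theta_j+\ddc u_{j,\ell},\qquad S_{j,\ell}:=T_{1,\ell}\wedge\cdots\wedge T_{j-1,\ell}\wedge\omega^{n-1-j}\qquad(1\le j\le p),\\
R_{j,\ell}:=T_{1,\ell}\wedge\cdots\wedge T_{j,\ell}\wedge\omega^{n-1-j},\qquad\mu_{j,\ell}:=R_{j,\ell}\wedge\omega\qquad(0\le j\le p).
\end{gather*}
Their cohomology classes do not depend on $\ell$. As $\ell\to\infty$, the forms $R_{j,\ell}$ and $\mu_{j,\ell}$ converge weakly on $U$ to
$$R_j:=T_1\wedge\cdots\wedge T_j\wedge\omega^{n-1-j}\quad\text{and}\quad\mu_j:=R_j\wedge\omega$$
respectively. Note that $K=\supp\mu_p$. We write $\E_{j,\ell}$ for $\E_{R_{j,\ell}}$.

Let $\pi:Y\to U$ be a connected covering, of finite or infinite degree. The manifold $Y$ is Stein, since every covering of a Stein manifold is Stein \cite{Stein}. Functions and currents on $U$ will be denoted by the same symbols as their pull-backs to $Y$. The first lemma holds on any such $Y$, and in particular on $U$.

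\begin{lemma}\label{le-transfer}
For every compact set $E\subset Y$, there are a compact set $E'\subset Y$ and a constant $C>0$ such that
$$\int_E g^2\,\mu_{j,\ell}\le C\Big(\E_{j-1,\ell}(g)+\int_{E'}g^2\,\mu_{j-1,\ell}\Big)$$
for all $1\le j\le p$, all $\ell$ and all locally Lipschitz functions $g$ on $Y$.
\end{lemma}

\begin{proof}
Choose $\zeta\in\mathscr C_c^\infty(Y)$ equal to $1$ on $E$, and put $E':=\supp\zeta$ and $h:=\zeta g$. Since $\mu_{j,\ell}=(\theta_j+\ddc u_{j,\ell})\wedge R_{j-1,\ell}$, Lemma \ref{le-hardy} gives
$$\int_Y h^2e^{u_{j,\ell}}\mu_{j,\ell}\le\int_Y e^{u_{j,\ell}}\big(dh\wedge\dc h+h^2\theta_j\big)\wedge R_{j-1,\ell}.$$
On $E'$, the functions $u_{j,\ell}$ are uniformly bounded, and the form in parentheses is at most a fixed multiple of $dg\wedge\dc g+g^2\omega$. The lemma follows.
\end{proof}

\begin{lemma}\label{le-cutoff}
There are functions $\eta_s\in\mathscr C_c^\infty(U)$, $s\ge1$, with values in $[0,1]$, and a constant $C_0$ with the following properties. On each compact subset of $U$ we have $\eta_s=1$ for $s$ large enough, and
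$$\int_U d\eta_s\wedge\dc\eta_s\wedge R_{j,\ell}\le\frac{C_0}s$$
for all $0\le j\le p$, $\ell$ and $s$. The same bound holds with $R_j$ in place of $R_{j,\ell}$.
\end{lemma}

\begin{proof}
Let $\kappa$ be a smooth non-decreasing function on $\R$, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$, with $\kappa'\le2$. Put $\eta_s:=\kappa(\rho/s)$. Then $d\eta_s\wedge\dc\eta_s\le2s^{-1}d\eta_s\wedge\dc\rho$. Since $\ddc\rho=-\omega$ on $U$, Stokes' formula gives
$$\int_U d\eta_s\wedge\dc\rho\wedge R_{j,\ell}=\int_U\eta_s\,\omega\wedge R_{j,\ell}\le\int_X\omega\wedge R_{j,\ell}.$$
The last integral is independent of $\ell$. The bound for $R_j$ follows by letting $\ell\to\infty$.
\end{proof}

It remains to construct weights satisfying \eqref{eq-weight}. Let $1\le m\le n$. A real $(1,1)$-form $\alpha$ is called \emph{$m$-positive} if $\alpha^i\wedge\omega^{n-i}>0$ for $1\le i\le m$. By G\aa rding's inequality \cite{Garding}, we have
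\begin{equation}\label{eq-garding}
\alpha_1\wedge\cdots\wedge\alpha_m\wedge\omega^{n-m}\ge0
\end{equation}
whenever each $\alpha_i$ is $m$-positive or semi-positive. The next result is due to Yau \cite{Yau} for $m=n$, to Dinew and Ko\l odziej \cite{DK} for $\theta=\omega$, and to Sz\'ekelyhidi \cite{Szekelyhidi} in general.

\begin{theorem}\label{th-hessian}
Let $\theta$ be a K\"ahler form on $X$ and let $\nu$ be a smooth positive volume form with $\int_X\nu=\int_X\theta^m\wedge\omega^{n-m}$. Then there is a smooth function $\varphi$ such that $\theta+\ddc\varphi$ is $m$-positive and $(\theta+\ddc\varphi)^m\wedge\omega^{n-m}=\nu$.
\end{theorem}

The following proposition is a Hessian version of a known fact: the class of a current of positive non-pluripolar mass contains a K\"ahler current which is more singular (see \cite{DDL}). We prove it by comparing the potential with the solution of an auxiliary equation, in the spirit of \cite{GPT}.

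\begin{proposition}\label{prop-weight}
After discarding finitely many values of $\ell$, there are a constant $\delta>0$ and smooth functions $w_{j,\ell}\ge0$ on $X$, for $1\le j\le p$, such that
\begin{itemize}
\item[(i)] $(T_{j,\ell}-\ddc w_{j,\ell})\wedge S_{j,\ell}\ge\delta\,\omega\wedge S_{j,\ell}$;
\item[(ii)] for every compact set $E\subset Y$ and every $0\le i\le j$,
$$\lim_{t\to\infty}\ \sup_\ell\ \mu_{i,\ell}\big(E\cap\{w_{j,\ell}>t\}\big)=0.$$
\end{itemize}
\end{proposition}

\begin{proof}
We can treat each $j$ separately. Put $m:=j+1\le n$. By \eqref{eq-hyp}, there is $\chi\in\mathscr C_c^\infty(U)$ such that $0\le\chi\le1/2$ and $\int_U\chi\,T_j^m\wedge\omega^{n-m}>0$. Put
$$V:=\int_X\theta_j^m\wedge\omega^{n-m},\qquad c_\ell:=V\Big(V-\int_X\chi\,T_{j,\ell}^m\wedge\omega^{n-m}\Big)^{-1}.$$
The sequence $(c_\ell)$ has a limit larger than $1$. Hence there is $b>1$ such that $c_\ell>b^m$ for all large $\ell$, and we keep only these indices. By Theorem \ref{th-hessian}, there are $m$-positive forms $\alpha_\ell=\theta_j+\ddc\varphi_\ell$ satisfying
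\begin{equation}\label{eq-hessian}
\alpha_\ell^m\wedge\omega^{n-m}=c_\ell(1-\chi)\,T_{j,\ell}^m\wedge\omega^{n-m}.
\end{equation}
We normalize $\varphi_\ell$ by $\max_X(\varphi_\ell-b\,u_{j,\ell})=0$ and define
$$w_{j,\ell}:=u_{j,\ell}-b^{-1}\varphi_\ell\ge0.$$
Then
\begin{equation}\label{eq-ddcw}
T_{j,\ell}-\ddc w_{j,\ell}=(1-b^{-1})\theta_j+b^{-1}\alpha_\ell.
\end{equation}
The form $S_{j,\ell}$ is the product of $\omega^{n-m}$ with $m-2$ K\"ahler forms. So \eqref{eq-garding} shows that $\alpha_\ell\wedge\beta\wedge S_{j,\ell}\ge0$ for every semi-positive $(1,1)$-form $\beta$. This means that $\alpha_\ell\wedge S_{j,\ell}\ge0$. As $\theta_j\ge\omega$, we obtain (i) with $\delta=1-b^{-1}$.

We next bound $w_{j,\ell}$ in $L^1$. Let $x_\ell$ be a point where $\varphi_\ell-b\,u_{j,\ell}$ attains its maximum. At this point,
$$\alpha_\ell\le\theta_j+b\,\ddc u_{j,\ell}\le b\,T_{j,\ell}.$$
Expanding the $m$-th power of $b\,T_{j,\ell}=\alpha_\ell+(b\,T_{j,\ell}-\alpha_\ell)$ and using \eqref{eq-garding} and \eqref{eq-hessian}, we get $c_\ell(1-\chi(x_\ell))\le b^m$. Since $c_\ell>b^m$, the point $x_\ell$ lies in $\supp\chi$. Consequently,
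$$\sup_X\varphi_\ell\ge b\,u_{j,\ell}(x_\ell)\ge b\inf_{\supp\chi}u_j>-\infty.$$
On the other hand, $\alpha_\ell\wedge\omega^{n-1}>0$, so $\Delta_\omega\varphi_\ell$ is bounded from below uniformly in $\ell$. By Green's formula on $(X,\omega)$, the difference between $\sup_X\varphi_\ell$ and the mean value of $\varphi_\ell$ is uniformly bounded. Since $u_{j,\ell}\le u_{j,1}$, it follows that
\begin{equation}\label{eq-L1}
\sup_\ell\int_X w_{j,\ell}\,\omega^n<\infty.
\end{equation}

Put $g_\ell:=\log(1+w_{j,\ell})$. We have $g_\ell^2\le w_{j,\ell}$ and
$$dg_\ell\wedge\dc g_\ell=(1+w_{j,\ell})^{-1}\ddc w_{j,\ell}-\ddc g_\ell.$$
For $0\le i\le j$, it follows from \eqref{eq-garding} and \eqref{eq-ddcw} that $\ddc w_{j,\ell}\wedge R_{i,\ell}\le T_{j,\ell}\wedge R_{i,\ell}$. Hence
\begin{equation}\label{eq-logenergy}
\int_X dg_\ell\wedge\dc g_\ell\wedge R_{i,\ell}\le\int_X T_{j,\ell}\wedge R_{i,\ell},
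\end{equation}
and the right-hand side is independent of $\ell$. We deduce that
$$\sup_\ell\int_E g_\ell^2\,\mu_{i,\ell}<\infty$$
for every compact set $E\subset U$ and $0\le i\le j$. For $i=0$ this follows from \eqref{eq-L1}, and the passage from $i-1$ to $i$ is given by \eqref{eq-logenergy} and Lemma \ref{le-transfer} on $U$. Chebyshev's inequality now yields (ii) when $Y=U$. The general case follows, because a compact subset of $Y$ is covered by finitely many relatively compact open sets on which $\pi$ is injective.
\end{proof}

\section{Poincar\'e inequalities on quasi-projective manifolds}\label{sec-quasiproj}

Since the weights are not uniformly bounded, we obtain a Poincar\'e inequality with an error term. It is a local form of the weak Poincar\'e inequalities of \cite{RW}.

\begin{proposition}\label{prop-weak}
Let $W\Subset Y$ be an open set and $\varepsilon>0$. There is a constant $M$ such that
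$$\inf_{c\in\R}\int_W(\phi-c)^2\,\mu_p\le M\int_Y d\phi\wedge\dc\phi\wedge R_p+\varepsilon$$
for every $\phi\in\mathscr C_c^\infty(Y)$ with $|\phi|\le1$.
\end{proposition}

\begin{proof}
We prove the following assertion by induction on $0\le j\le p$. For every compact set $E\subset Y$ and every $\varepsilon>0$, there is a constant $M$ such that
\begin{equation}\label{eq-induction}
\min_{|c|\le1}\int_E(\phi-c)^2\,\mu_{j,\ell}\le M\,\E_{j,\ell}(\phi)+\varepsilon
\end{equation}
for all $\ell$ and all Lipschitz functions $\phi$ with compact support and $|\phi|\le1$. For $j=0$, this follows from the usual Poincar\'e inequality on a connected, smoothly bounded, relatively compact domain containing $E$.

Let $j\ge1$. For each fixed $\ell$ the forms involved are smooth, so by density we can assume that $\phi$ is smooth. Let $E'$ and $C$ be as in Lemma \ref{le-transfer}. Let $M'$ be the constant given by the induction hypothesis for $E'$ and $\varepsilon/(4C)$. By Proposition \ref{prop-weight}(ii), we can choose $t$ such that
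$$\mu_{j,\ell}\big(E\cap\{w_{j,\ell}>t\}\big)\le\varepsilon/16\qquad\text{for all }\ell.$$
By Proposition \ref{prop-weight}(i), we can apply Proposition \ref{prop-exchange} on $Y$ to $T_{j,\ell}$, $S_{j,\ell}$ and $w_{j,\ell}$. We obtain a Lipschitz function $\psi$ with compact support such that $|\psi|\le1$ and
$$\E_{j-1,\ell}(\psi)+\int_Y e^{-w_{j,\ell}}(\phi-\psi)^2\,\mu_{j,\ell}\le\delta^{-1}\E_{j,\ell}(\phi).$$
Since $|\phi-\psi|\le2$, it follows that
$$\int_E(\phi-\psi)^2\,\mu_{j,\ell}\le e^t\delta^{-1}\E_{j,\ell}(\phi)+\varepsilon/4.$$
By Lemma \ref{le-transfer} and the induction hypothesis applied to $\psi$, there is $c\in[-1,1]$ such that
$$\int_E(\psi-c)^2\,\mu_{j,\ell}\le C(1+M')\,\E_{j-1,\ell}(\psi)+\varepsilon/4\le C(1+M')\delta^{-1}\E_{j,\ell}(\phi)+\varepsilon/4.$$
These two estimates give \eqref{eq-induction} with $M:=2\delta^{-1}\big(e^t+C(1+M')\big)$.

Now take $j=p$ and $E=\overline W$, and fix a smooth $\phi$. Let $\ell\to\infty$ along a subsequence for which the minimizing constants $c$ converge. The energies $\E_{p,\ell}(\phi)$ converge to $\int_Y d\phi\wedge\dc\phi\wedge R_p$. The integral of a non-negative continuous function over the open set $W$ is lower semi-continuous under weak convergence of positive measures. The proposition follows.
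\end{proof}

\begin{lemma}\label{le-nonempty}
The set $K$ is non-empty.
\end{lemma}

\begin{proof}
We work on $U$. Suppose that $\mu_p=0$, and let $j\ge1$ be the smallest index with $\mu_j=0$. Choose an open set $W\Subset U$ such that $a:=\mu_{j-1}(W)>0$. By Proposition \ref{prop-weight}(ii), there is $t$ such that $\mu_{j-1,\ell}(W\cap\{w_{j,\ell}>t\})\le a/2$ for all $\ell$. Multiplying the inequality in Proposition \ref{prop-weight}(i) by $\omega$, we get
$$\delta\,\mu_{j-1,\ell}\le\mu_{j,\ell}-\ddc w_{j,\ell}\wedge R_{j-1,\ell}.$$
Lemma \ref{le-hardy} with $v=-w_{j,\ell}$ and $h=\eta_s$, combined with Lemma \ref{le-cutoff}, then yields
$$\delta\int_U\eta_s^2\,e^{-w_{j,\ell}}\,\mu_{j-1,\ell}\le\int_U\eta_s^2\,\mu_{j,\ell}+\frac{C_0}s.$$
Take $s$ so large that $\eta_s=1$ on $W$, and let $\ell\to\infty$. We obtain $\delta e^{-t}a/2\le C_0/s$, which is false for large $s$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th-bertini}]
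Let $F$ be a non-empty subset of $\pi^{-1}(K)$ which is open and closed in $\pi^{-1}(K)$. Assume that $\pi$ maps $F$ homeomorphically onto a closed subset of $U$. We claim that
\begin{equation}\label{eq-claim}
F=\pi^{-1}(K).
\end{equation}

Suppose that $F':=\pi^{-1}(K)\setminus F$ is non-empty. The sets $F$ and $F'$ are disjoint and closed in $Y$. Let $W\Subset Y$ be an open set meeting both of them. Since they are open in the support of $\mu_p$, we have
$$a:=\min\{\mu_p(F\cap W),\,\mu_p(F'\cap W)\}>0.$$
The set $F\cap\pi^{-1}(\supp\eta_s)$ is compact. Choose $h_s\in\mathscr C_c^\infty(Y\setminus F')$ with values in $[0,1]$ and equal to $1$ near this set, and put $\phi_s:=h_s\cdot(\eta_s\circ\pi)$. Then $\phi_s=\eta_s\circ\pi$ near $F$, and $\phi_s=0$ near $F'$. As $R_p$ is supported in $F\cup F'$ and $\pi$ is injective on $F$, Lemma \ref{le-cutoff} gives
$$\int_Y d\phi_s\wedge\dc\phi_s\wedge R_p=\int_{\pi(F)}d\eta_s\wedge\dc\eta_s\wedge R_p\le\frac{C_0}s.$$
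For large $s$ we have $\phi_s=1$ on $F\cap W$ and $\phi_s=0$ on $F'\cap W$. Hence, for every $c\in\R$,
$$\int_W(\phi_s-c)^2\mu_p\ge a\big((1-c)^2+c^2\big)\ge a/2.$$
This contradicts Proposition \ref{prop-weak} with $\varepsilon=a/4$ when $s\to\infty$. So \eqref{eq-claim} holds.

For $Y=U$, the claim says that $K$ is connected. Together with Lemma \ref{le-nonempty}, this proves (i).

For (ii), let $\pi:Y\to U$ be the covering associated with the image of $\pi_1(N)$ in $\pi_1(U)$. It has a section $\sigma$ over $N$, and $\sigma(N)$ is open and closed in $\pi^{-1}(N)$. Thus \eqref{eq-claim} applies to $F:=\sigma(K)$. Since $K$ is non-empty, the covering has only one sheet. In other words, $\pi_1(N)\to\pi_1(U)$ is surjective.
\end{proof}

\section{Julia sets and bifurcation loci}\label{sec-dynamics}

\begin{proof}[Proof of Theorem \ref{th-julia}]
The restriction of the Green current $T$ to $U:=\PP^k\setminus Z$ is admissible. Since $p+1\le k$, the current $T^{p+1}$ has mass $1$ on $\PP^k$, and it has no mass on $Z$. Theorem \ref{th-bertini} with $T_1=\cdots=T_p=T$ shows that $J_p\cap U$ is connected.
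\end{proof}

To treat parameter spaces, we need the following known property. We include a short proof.

\begin{lemma}\label{le-bif}
The bifurcation current of an algebraic family is admissible.
\end{lemma}

\begin{proof}
The potential $L$ is continuous, so we only have to extend the current. An element $f$ of $\End_d^k$ is given by a homogeneous polynomial map $P:\C^{k+1}\to\C^{k+1}$ of degree $d$, up to a scalar. This identifies $\End_d^k$ with the complement of the resultant hypersurface $\{\Res=0\}$ in a projective space $\PP^{N_0}$. Let $e$ be the degree of $\Res$, and put
$$r(f):=\log\frac{|\Res(P)|}{\|P\|^e}.$$
Then $\ddc r=-e\,\omega_{\rm FS}$ on $\End_d^k$.

Normalize $\|P\|=1$ and let $z$ be a unit vector. The map $P-\langle\cdot,z\rangle^dP(z)$ vanishes at $z$, so its resultant is zero. As $\Res$ is Lipschitz on bounded sets, we get $|\Res(P)|\le C\|P(z)\|$, where $C$ denotes constants depending only on $k$ and $d$. The norm of the differential of $f$ at $[z]$ is at most $C/\|P(z)\|$, hence at most $Ce^{-r(f)}$. It follows that $L+kr$ is bounded from above on $\End_d^k$. Moreover,
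$$ke\,\omega_{\rm FS}+\ddc(L+kr)=\ddc L\ge0\qquad\text{on }\End_d^k.$$
Therefore $L+kr$ extends to a $ke\,\omega_{\rm FS}$-psh function on $\PP^{N_0}$, and $\ddc L$ extends to a closed positive current on $\PP^{N_0}$.

For a family parametrized by $\Lambda$, choose a smooth projective compactification of $\Lambda$ on which the map to $\PP^{N_0}$ extends holomorphically. The potential $L+kr$ is finite on $\Lambda$. So the pull-back of the above current is well defined, and it extends $\Tb$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-bif}]
The first assertion follows from Lemma \ref{le-bif} and Theorem \ref{th-bertini}. For rational maps of degree $d$, we have $\Tb^{2d-2}\ne0$ by \cite{BB}. For polynomials of degree $d$, we have $\Tb^{d-1}\ne0$ by \cite{DujardinFavre}. The lower powers are then non-zero as well, which gives (i) and (ii).
\end{proof}

\end{document}
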